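\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\pt}[1]{\mathsf{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Percolation on Penrose tilings]{Sharpness and continuity of the percolation transition on Penrose tilings}
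\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Bernoulli bond and site percolation on the graph of a rhombic Penrose tiling. We prove that all Penrose tilings have the same critical probability, that cluster sizes decay exponentially below it, and that dual cluster sizes decay exponentially above it. In particular, the critical probabilities of the graph and of its dual add up to one. We also prove that almost every Penrose tiling has no infinite cluster at criticality, so that the percolation density is continuous. The main tool is a box-crossing estimate with a bounded number of defects, which rests on the fact that flipping a Conway worm reflects the whole tiling. As an application we obtain Lifshits tails throughout the subcritical phase.
\end{abstract}

\maketitle

\section{Introduction}

Penrose tilings are the standard model of a planar quasicrystal, and Bernoulli percolation is the simplest way to add disorder to them. On periodic graphs the percolation transition is well understood. The theorems of Harris and Kesten \cite{Har60,Kes80} settle the square lattice. Exponential decay below the critical point holds on all quasi-transitive graphs \cite{Men86,AB87,AV08}. The absence of a critical infinite cluster has recently been proved on $\ZZ^d$, following \cite{KN24}, and announced for bond percolation on all quasi-transitive graphs with $p_c<1$, see \cite{Gou26,OAI26}. These results depend on a large group of automorphisms. A typical Penrose tiling has no symmetry at all.

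Ergodic theory is a partial substitute. Hof \cite{Hof98} showed that, for almost every Penrose tiling, two natural definitions of the critical probability agree and there is at most one infinite cluster. M\"uller and Richard \cite{MR13} extended his ergodic theorem to general randomly coloured point sets and graphs, with a view to the spectral theory of subcritical percolation graphs. That application needs exponential decay of the cluster size. They proved such decay for small $p$ and posed its extension up to criticality as an open question \cite[Sect.~1]{MR07}. Grimmett and Manolescu \cite{GM14} proved criticality and box crossing for isoradial graphs, including the graphs formed by the diagonals of Penrose rhombi. Their edge probabilities depend on the angles in such a way that the star--triangle transformation applies. No such identity is available for the homogeneous model on the Penrose graph.

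Stationarity cannot decide these questions. For unimodular random graphs the transition need not be sharp \cite{BPT17} and need not be continuous \cite{AH17}. Example~\ref{ex} shows that sharpness fails even for linearly repetitive graphs.

Our \emph{first main result}, Theorem~\ref{sharp}, is that the transition is sharp on every Penrose tiling, with constants that do not depend on the tiling. The proof starts from de Bruijn's description of singular pentagrids \cite{dB81}. As the internal parameter of a Penrose tiling varies, the tiling changes along one line at a time, and each change has the same effect as the reflection in that line. A path can therefore be carried across such a change by reflecting the part between its first and its last visit to the line. This creates only two gaps. By repeating the operation we fold an arbitrary long path into a crossing of a prescribed rectangle, with a number of gaps that does not depend on the scale. The result, Theorem~\ref{defects}, replaces the Russo--Seymour--Welsh estimate \cite{Rus78,SW78,KST23}.

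Our \emph{second main result}, Theorem~\ref{crit}, is that almost every Penrose tiling has no infinite cluster at the critical point. Here the gaps cannot be closed by raising $p$. We use Theorem~\ref{defects} to bound the number of disjoint crossings. This bound allows us to glue paths to their mirror images in the two tilings with fivefold symmetry, and the substitution spreads the resulting connections over the plane.

Several ingredients have well-known sources. Reflecting parts of a path goes back to Hammersley and Welsh \cite{HW62}, and transporting crossings through a sequence of tilings is the strategy of \cite{GM14}. We use the splitting argument of van den Berg and Kesten \cite{BK85}, exploration and sprinkling as in \cite{ACCFR83,GM90}, and sharp thresholds as in \cite{BR06}. The case distinction according to the heights of a crossing in Lemma~\ref{glue} is in the spirit of \cite{Tas16}.

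Section~\ref{sec:sharp} describes the model and states the results on sharpness. Section~\ref{sec:crit} treats the critical point and Section~\ref{sec:lif} the Laplacian. The last three sections contain the proofs.

\section{Sharpness of the phase transition}\label{sec:sharp}

\subsection{Penrose tilings}

We identify the plane with $\CC$ and write $\langle a,b\rangle:=\Re(a\bar b)$, $\zeta:=\mathrm e^{2\pi\mathrm i/5}$ and $\varphi:=(1+\sqrt5)/2$. The closed disc of radius $r$ about $z$ is $B_r(z)$, and $B_r:=B_r(0)$. For $j\in\ZZ/5\ZZ$ put
\[
t_j(z,w):=\langle z,\zeta^j\rangle+\langle w,\zeta^{2j}\rangle .
\]
The \emph{pentagrid} with parameter $w\in\CC$ consists of the lines $\{z:t_j(z,w)=k\}$, $k\in\ZZ$. The parameter is \emph{regular} if no point lies on three lines. With $\psi(t):=\lfloor t\rfloor+\frac12-t$, the map
\begin{equation}\label{dual}
z\mapsto\tfrac25\sum_j\lfloor t_j(z,w)\rfloor\zeta^j=z+\tfrac25\sum_j\psi\big(t_j(z,w)\big)\zeta^j
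\end{equation}
is constant on each mesh of the pentagrid. For regular $w$ it sends the four meshes around a crossing point to the corners of a rhombus of side $2/5$. These rhombi form a Penrose tiling $T_w$ \cite{dB81}.

Let $\XX$ be the closure of the set of all translates of the $T_w$. Up to similarity, it consists of all rhombic Penrose tilings. On any bounded set, every $T\in\XX$ coincides with a translate of some $T_w$. The space $\XX$ carries a unique translation-invariant probability measure $\mu$, which is ergodic. It is linearly repetitive: every patch of radius $r\ge1$ occurs in every disc of radius $Cr$ of every tiling. We refer to \cite{BG13,GS87,Rob96} for these facts.

\subsection{Percolation as a random colouring}

We treat bond and site percolation together, in a form that is symmetric under duality. For \emph{bond percolation}, the \emph{sites} of $T$ are its vertices, the midpoints of its edges and the centres of its rhombi, with the adjacency of the barycentric subdivision. Vertices are permanently white, centres are permanently black, and midpoints are random. For \emph{site percolation}, the sites are the vertices and the centres, and two sites are adjacent if they are joined by an edge or by half a diagonal. Centres are permanently black and vertices are random.

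Under $\PP_{T,p}$ the random sites are independently white with probability $p$ and black otherwise. White clusters correspond to the usual open clusters. Black clusters correspond to the closed clusters of the dual graph in the bond case, and of the matching graph in the site case. We fix one of the two models.

A \emph{path} is a self-avoiding sequence of adjacent sites. Its steps have length at most $1$. No two sites of the same permanent colour are adjacent. By following the rhombi along a segment, one verifies the following property and its analogue for the other colour.
\begin{itemize}
\item[(C)] Two sites at distance at most $r$ that are not permanently black are joined by a path of at most $C(r)$ such sites.
\end{itemize}

The sites form a triangulation. We give each closed cell of its barycentric dual the colour of its site. The cells have diameter at most $1$, and three of them meet at each corner. Thus a monochromatic curve can be pushed into the interior of its colour, and curves of opposite colours cannot cross. A \emph{circuit around} a disc is a closed curve that avoids the disc and has non-zero winding number around it. A \emph{circuit in} the annulus $A_n:=\{n<|z|<2n\}$ is always a circuit around $B_n$. We use planar duality and the Harris and BK inequalities as presented in \cite{Gri99}.

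\subsection{Results}

The following finite-size criterion is standard.

\begin{lemma}\label{finite}
There is $\varepsilon_0>0$ with the following property. Suppose that
\begin{equation}\label{sub}
\inf_{T\in\XX}\PP_{T,p}(A_n\text{ contains a black circuit})>1-\varepsilon_0\qquad\text{for some }n\ge10.
\end{equation}
Then there are $c,C>0$ such that, for every $T\in\XX$ and every site $x$,
\begin{equation}\label{exp}
\PP_{T,p}(x\text{ lies in a white cluster with at least $s$ sites})\le C\mathrm e^{-cs},\qquad s\ge1.
\end{equation}
The same holds with the colours exchanged.
\end{lemma}

\begin{definition}
White is \emph{subcritical} at $p$ if \eqref{sub} holds. A path or curve is white \emph{with at most $m$ defects} if it becomes white after at most $m$ random sites are recoloured. The same terms are used for black.
\end{definition}

Our main technical result is

\begin{theorem}[Circuits with boundedly many defects]\label{defects}
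There are constants $m_0,n_0$ and $c_0>0$ such that the following holds. If a colour is not subcritical at $p$, then for all $T\in\XX$ and $n\ge n_0$
\[
\PP_{T,p}(A_n\text{ contains a circuit of that colour with at most $m_0$ defects})\ge c_0 .
\]
\end{theorem}

It leads to

\begin{theorem}[Sharpness]\label{sharp}
There is $p_c\in\,]0,1[$ such that white is subcritical precisely for $p<p_c$ and black is subcritical precisely for $p>p_c$. Moreover:
\begin{enumerate}
\item For $p<p_c$, white clusters obey \eqref{exp}, uniformly in $T\in\XX$.
\item For $p>p_c$, black clusters obey \eqref{exp}, uniformly in $T\in\XX$. Every $T\in\XX$ almost surely has exactly one infinite white cluster. The probability that a given vertex belongs to it is bounded away from zero, uniformly in $T$ and in the vertex.
\end{enumerate}
\end{theorem}

\begin{remarks}
(i) There are no exceptional tilings. The graph $G$ of any Penrose tiling, singular or not, has critical probability $p_c$, and the mean cluster size is bounded for each $p<p_c$.

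(ii) If $G^{\mathrm d}$ and $G^{\mathrm m}$ denote the dual and the matching graph of $G$, then
\[
p_c^{\mathrm{bond}}(G)+p_c^{\mathrm{bond}}(G^{\mathrm d})=1,\qquad p_c^{\mathrm{site}}(G)+p_c^{\mathrm{site}}(G^{\mathrm m})=1 .
\]
\end{remarks}

Linear repetitivity and unique ergodicity alone do not imply such a theorem. The recursion in the following example is familiar from fractal percolation \cite{CCD88}.

\begin{example}\label{ex}
Consider the substitution on $\ZZ^2$ with the letters \emph{strong} and \emph{weak}, which replaces a letter by a $5\times5$ block of the same letter with the centre changed. It is primitive, so its hull is linearly repetitive and uniquely ergodic. Put $M$ vertices near each strong point and one vertex at each weak point, and join vertices that belong to equal or neighbouring points. Consider site percolation with $p\in[\delta/2,\delta]$, where $\delta=10^{-3}$ and $(1-\delta/2)^M\le\delta$.

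Call a strong point \emph{sound} if it has an open vertex, and a weak point sound if it has none. A block of level $k+1$ is sound if at most one of its $24$ non-central sub-blocks is not. The failure probabilities obey $\delta_0\le\delta$ and $\delta_{k+1}\le276\,\delta_k^2$, so their sum is less than $1$. The \emph{core} of a sound point is the point, and the core of a sound block is the union of the cores of its sound non-central sub-blocks. By induction, cores are connected, and adjacent sound blocks of equal level have adjacent cores.

If all blocks containing the origin are strong, the origin therefore percolates with positive probability. For almost every element of the hull, however, the origin lies in the central sub-block of a weak block at infinitely many levels. Then it is almost surely surrounded by a closed circuit. Hence the critical probability is not constant on the hull, and \eqref{exp} fails on an interval below its almost sure value.
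\end{example}

\section{The critical point}\label{sec:crit}

\begin{theorem}[No percolation at criticality]\label{crit}
For $\mu$-almost every $T\in\XX$, there is $\PP_{T,p_c}$-almost surely no infinite cluster of either colour.
\end{theorem}

Let $V_T$ be the vertex set of $T$. The \emph{percolation density} is
\[
\theta(p):=\int_\XX\mathrm d\mu(T)\sum_{x\in V_T\cap[0,1[^2}\PP_{T,p}(x\text{ lies in an infinite white cluster}).
\]

\begin{cor}\label{cont}
The function $\theta$ is continuous on $[0,1]$, and it is positive precisely for $p>p_c$. For \emph{every} $T\in\XX$, the vertices in infinite white clusters have density zero $\PP_{T,p_c}$-almost surely.
\end{cor}

\begin{remark}
We do not know whether the null set in Theorem~\ref{crit} is empty. This would follow if Theorem~\ref{defects} held with $m_0=0$.
\end{remark}

\section{Application to the Laplacian}\label{sec:lif}

Consider bond percolation, and let $\Delta\ge0$ be the combinatorial Laplacian of the open subgraph on $\ell^2(V_T)$. Its integrated density of states is
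\[
N(E):=\int_\XX\mathrm d\mu(T)\sum_{x\in V_T\cap[0,1[^2}\EE_{T,p}\big\langle\delta_x,1_{[0,E]}(\Delta)\delta_x\big\rangle .
\]
The following asymptotics was obtained in \cite[Sect.~5]{MR07} for small $p$.

\begin{cor}[Lifshits tails]\label{lif}
For every $p\in\,]0,p_c[$ there are $c,C>0$ such that
\[
\exp(-CE^{-1/2})\le N(E)-N(0)\le\exp(-cE^{-1/2})
\]
for all sufficiently small $E>0$.
\end{cor}

\section{Proofs of results in Section~\ref{sec:sharp}}

All arguments in this section and the next are symmetric in the two colours.

\begin{proof}[Proof of Lemma~\ref{finite}]
Tile the plane by squares of side $n$. Call a square with centre $z$ bad if $z+A_n$ contains no black circuit. Each square is bad with probability less than $\varepsilon_0$, and squares whose centres are more than $5n$ apart are independent. A white cluster with $s$ sites, where $s$ is large, has diameter greater than $4n$ and therefore meets only bad squares. These squares contain a connected set of $k\ge cs/n^2$ squares that includes the square of $x$. There are at most $C^k$ such sets, and each is entirely bad with probability at most $\varepsilon_0^{k/C}$, where $C$ is an absolute constant.
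\end{proof}

\subsection{Reflections of Penrose tilings}

Let $\Lambda:=\{(z,w):t_j(z,w)\in\ZZ\text{ for all }j\}$ and
\[
\Lambda_1:=\{(x,u)\in\RR^2:(2x,2u)\in\Lambda\},\qquad \Lambda_2:=\{(y,v)\in\RR^2:(2\mathrm iy,2\mathrm iv)\in\Lambda\}.
\]
A \emph{wall} is a pair of lines
\[
(L,L^*)=\big(\zeta^j\{\Re z=x\},\ \zeta^{2j}\{\Re w=u\}\big),\qquad(x,u)\in\Lambda_1,\quad j\in\ZZ/5\ZZ .
\]
We write $\sigma_L$ for the reflection in $L$. Two tilings \emph{agree at} $z$ if they have the same rhombi containing $z$. If $z$ is a site, then its kind and its neighbours are the same in both tilings.

\begin{lemma}\label{walls}
\begin{enumerate}
\item For $(\lambda,\lambda^*)\in\Lambda$ we have $T_w+\lambda=T_{w+\lambda^*}$. We have $\sigma_LT_w=T_{\sigma_{L^*}w}$ for every wall, and also for $L=\{\Im z=y\}$, $L^*=\{\Im w=v\}$ with $(y,v)\in\Lambda_2$.
\item There is $\kappa\ge1$ such that a closed axis-parallel rectangle contains at most one point of $\Lambda_1$ if its area is at most $1/\kappa$, and at least one point if its area is at least $\kappa$. The same holds for $\Lambda_2$.
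\item A parameter is regular if and only if it lies on no line $L^*$ of a wall. If $w,w'$ are regular and no wall satisfies both $\dist(z,L)\le1$ and $L^*\cap[w,w']\ne\varnothing$, then $T_w$ and $T_{w'}$ agree at $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). We have $t_j(\bar z,\bar w)=t_{-j}(z,w)$ and $t_j(\zeta z,\zeta^2w)=t_{j-1}(z,w)$. The function $\psi$ is $1$-periodic, and it is odd off the integers. Hence \eqref{dual} gives
\[
T_w+\lambda=T_{w+\lambda^*},\qquad\overline{T_w}=T_{\bar w},\qquad-T_w=T_{-w},\qquad\zeta T_w=T_{\zeta^2w}.
\]
The reflections in question are compositions of these maps.

(ii). Since $\sum_jt_j=0$, each of $\Lambda_1$ and $\Lambda_2$ is defined by the two linearly independent conditions $t_1,t_2\in\ZZ$. So both are lattices. The group $\Lambda$ is invariant under $(z,w)\mapsto(\zeta z,\zeta^2w)$. As $\varphi=-\zeta^2-\zeta^3$, both lattices are invariant under $(x,u)\mapsto(\varphi x,-u/\varphi)$. A power of this map takes any non-degenerate rectangle to one of the same area and of aspect ratio at most $\varphi$. This proves the claim.

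(iii). Any three residues modulo $5$ have the form $j-d,j,j+d$. Let $z$ be a triple point of the pentagrid $w$ with these directions. After a rotation we may assume $j=0$. Then $t_0$ and $t_d+t_{-d}$ are integers at $(z,w)$, and hence so is the sum of the two remaining $t_i$. Since $t_i(2\Re z,2\Re w)=t_i(z,w)+t_{-i}(z,w)$, we get $(\Re z,\Re w)\in\Lambda_1$. Thus $z\in L$ and $w\in L^*$ for some wall. Conversely, if $w\in L^*$ for a wall with $j=0$, then $t_0$ and $t_1+t_4$ are integers along $L$, so $L$ contains triple points.

By \eqref{dual}, a rhombus lies within distance $1$ of its crossing point. When the parameter moves along $[w,w']$, this point moves continuously, and the rhombus stays the same until a third line passes through the point. For a rhombus containing $z$ this would produce a wall of the excluded kind.
\end{proof}

\subsection{Rearranging paths}

\begin{definition}
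Let $\pi$ be a path in $T$. An \emph{$m$-rearrangement of $\pi$ in $T'$} consists of a partition of $\pi$ into consecutive subpaths $\pi_1,\dots,\pi_l$, $l\le m$, and of isometries $g_1,\dots,g_l$ such that
\begin{itemize}
\item $g_sT$ agrees with $T'$ at every site of $g_s\pi_s$, and
\item $g_s\pi_s$ ends within distance $m$ of the start of $g_{s+1}\pi_{s+1}$.
\end{itemize}
The concatenation of the $g_s\pi_s$ is the \emph{trace} of the rearrangement. It may intersect itself.
\end{definition}

The next lemma is the geometric core of the paper.

\begin{lemma}\label{transport}
For every $K>0$ there is $m$ with the following property. Let $r\ge1$ and $z\in\CC$, and let $w,w'$ be regular with $|w-w'|\le K/r$. Then there is a set $\cH$ of at most $m$ isometries such that every path $\pi$ of $T_w$ in $B_r(z)$ has an $m$-rearrangement in $T_{w'}$ with isometries from $\cH$. Its trace lies in $B_{mr}(z)$, and the two ends of the trace lie within distance $m$ of the corresponding ends of $\pi$.
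\end{lemma}

\begin{proof}
Only finitely many walls have both $L$ and $L^*$ meeting given bounded sets. By Lemma~\ref{walls}(iii), a small perturbation of $w'$ therefore does not change $T_{w'}$ in a prescribed disc. So we may assume that no point of $[w,w']$ belongs to two walls, and that $|w-w'|\le2K/r$.

Divide $[w,w']$ into consecutive half-open \emph{stages}, the $s$-th of length $1/(128\kappa sr)$, except that the last may be shorter. Since the harmonic series diverges, the number of stages is bounded in terms of $K$. A wall is \emph{active} in stage $s$ if $L^*$ meets this stage and $\dist(z,L)\le64sr$. By Lemma~\ref{walls}(ii), each stage has at most one active wall in each of the five directions.

We move the parameter from $w$ to $w'$, starting from the trivial rearrangement. Whenever we cross an active wall, we apply the following operation. If the current trace has sites within distance $1$ of $L$, we reflect in $L$ the part of the trace from the first to the last such site, both included. Otherwise we do nothing.

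Each operation makes at most two new cuts. It lengthens at most two steps of the trace, by at most $2$ each, and it moves each end by at most $2$. After $J$ operations, the trace consists of at most $2J+1$ isometric copies of subpaths of $\pi$, each of diameter at most $2r$. The gaps between them have total length at most $6J$. Hence the trace lies within distance
\[
r+2J+(2J+1)2r+6J\le(3+12J)r
\]
of $z$. During stage $s$ we have $J\le5s$, so the trace stays in $B_{63sr}(z)$.

It remains to check that we always have a rearrangement in the current tiling. Between active walls, the tiling does not change at any point of the trace, by Lemma~\ref{walls}(iii). Suppose that we cross an active wall at $w_0$. Choose a regular parameter $w^-$ on the segment just before $w_0$, and put $w^+:=\sigma_{L^*}w^-$. Then $T_{w^+}=\sigma_LT_{w^-}$, so the reflected part of the trace has the required property in $T_{w^+}$. If $w^-$ is close enough to $w_0$, the two tilings agree at all points of $B_{63sr}(z)$ at distance greater than $1$ from $L$. So the remaining part has the required property too. Finally, $T_{w^+}$ agrees throughout this disc with the tilings just after $w_0$ on the segment.

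The active walls do not depend on $\pi$, and their number is bounded in terms of $K$. We take for $\cH$ the products of all subsequences of their reflections.
\end{proof}

Next we convert rearrangements into probability estimates.

\begin{lemma}\label{transfer}
For every integer $m$ there is $m'$ with the following property. Let $T,T'\in\XX$, let $\cH$ be a set of at most $m$ isometries, and let $D_0,D_1$ be subsets of a bounded set $D$. Suppose that, with $\PP_{T,p}$-probability at least $c$, some white path has an $m$-rearrangement in $T'$ with isometries from $\cH$ whose trace leads from $D_0$ to $D_1$ in $D$. Then, with $\PP_{T',p}$-probability at least $cm^{-m-1}$, a white path with at most $m'$ defects leads from $D_0$ to $D_1$ within distance $m'$ of $D$.
\end{lemma}

\begin{proof}
At the cost of the factor $m^{-m-1}$ we fix the sequence $g_1,\dots,g_l$. The event then says that one of finitely many tuples $(\pi_1,\dots,\pi_l)$ of pairwise disjoint paths is white.

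We first claim that its probability does not decrease if $\pi_s$ is instead required to be white in $\omega_s$, where $\omega_1,\dots,\omega_l$ are independent configurations. As in \cite{BK85}, replace the colours of the random sites by $l$ independent copies, one site at a time. Condition on all other variables. If the event still depends on the site, then before the replacement it has probability $p$. Each tuple uses the site at most once. So after the replacement the event occurs as soon as one member of a certain non-empty set of copies is white. This proves the claim.

Define $\omega'_s(x):=\omega_s(g_s^{-1}x)$ whenever $x$ and $g_s^{-1}x$ are random sites of $T'$ and $T$, and colour the other random sites of $T'$ independently. The $\omega'_s$ are independent with law $\PP_{T',p}$. With probability at least $cm^{-m-1}$ there is a trace from $D_0$ to $D_1$ in $D$ whose $s$-th piece is a white path in $\omega'_s$.

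Let $V$ be the set of sites of $T'$ in $D$ that are not permanently black, and put $S_0:=V\cap D_0$. Given $S_{s-1}$, let $U_s$ consist of the sites of $V$ within distance $m$ of $S_{s-1}$. Let $S_s\supseteq U_s$ consist of the sites that can be reached from $U_s$ by a path in $V$ whose interior sites lie outside $U_s$ and are white in $\omega'_s$. By induction, the $s$-th piece of the trace lies in $S_s$. So $S_l$ meets $D_1$ with probability at least $cm^{-m-1}$.

The set $S_s$ is found by an exploration that reveals $\omega'_s$ only on $S_s\setminus U_s$. No site is revealed in two different rounds. Hence the law of $S_l$ does not change if all $\omega'_s$ are replaced by one and the same configuration. In that case, by (C), every site of $S_l$ is joined to $S_0$ by a white path with at most $(l+1)(C(m)+1)$ defects, within distance $C(m)$ of $D$.
\end{proof}

\subsection{Folding}

\begin{proof}[Proof of Theorem~\ref{defects}]
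Suppose that white is not subcritical. Let $N$ be a large absolute constant, to be fixed in Step~3, and put $r:=6n/N$ and $\rho:=10^{-4}r$. We assume that $n$ is large.

\emph{Step 1: a long path.} In some tiling, a white curve crosses $A_{4Nr}$ with probability at least $\varepsilon_0/2$. Cover the inner disc by discs of radius $r$. We obtain a regular $w$ and a point $z_0$ such that, with probability at least $c(N)>0$, the tiling $T_w$ contains a white path $\pi$ of the following kind. It starts in $B_r(z_0)$ and consists of $N$ consecutive \emph{segments}. Each segment ends at the first site whose distance from its start is at least $r$ in the maximum norm.

At least half of the segments move by $r$ or more horizontally, or at least half do so vertically. One of these alternatives has probability at least $c(N)/2$. We assume that it is the first; otherwise exchange the two coordinates below. We will show that every horizontal rectangle $R$ of length $Nr/3=2n$ and height $Nr/300=n/50$, in every tiling, is crossed lengthwise by a white path with boundedly many defects, with probability bounded below. It suffices to consider a tiling $T_{w'}$. Let $z_1$ be the point on the long axis of $R$ at distance $Nr/20$ to the left of $R$.

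\emph{Step 2: folding the path.} A product $g$ of translations and reflections from Lemma~\ref{walls}(i) maps $T_w$ to $T_{w(g)}$, where $w(g)$ is given by that lemma. Call $g$ \emph{admissible} if the real and imaginary parts of $w(g)-w'$ have modulus at most $2\kappa/\rho$. By Lemma~\ref{walls}(ii) there is an admissible translation $g_0$ with $|g_0z_0-z_1|\le r$.

Let $g$ be admissible and let $I$ be an open interval of length $\rho$. By the same lemma there is $(x,u)\in\Lambda_1$ with
\begin{equation}\label{bisect}
x\in I,\qquad\big|u-\tfrac12\Re\big(w(g)+w'\big)\big|\le\kappa/\rho .
\end{equation}
The reflection $\sigma$ in $\{\Re z=x\}$ replaces $\Re w(g)$ by $2u-\Re w(g)$ and leaves $\Im w(g)$ unchanged. So $\sigma g$ is admissible. Horizontal lines are treated in the same way, using $\Lambda_2$.

Start from $g_0\pi$ and treat the segments in order. Suppose that the current image of a segment starts at abscissa $a$ and has horizontal displacement $d$. We can change this displacement to $-d$, up to an error of at most $2\rho$. If $|d|\le\rho$, nothing needs to be done. Otherwise let $I$ be the interval between $a$ and $a+\rho\operatorname{sgn}d$, and choose $x$ as in \eqref{bisect}. Reflect the remainder of the path, beginning with the first site of the segment that lies on or beyond the line $\{\Re z=x\}$. This does not lengthen any step. Independently, we can reverse the vertical displacement. The two reflections commute and affect different coordinates of the parameter, so all isometries that occur are admissible.

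Choose the signs so that, apart from the errors, all horizontal displacements are non-negative and all partial sums of the vertical displacements lie in $[-r-1,r+1]$. The folded path advances horizontally by at least $Nr/2-2\rho N\ge0.49Nr$. It stays within distance $5r+2\rho N$ of the horizontal line through $z_1$. All pairs $(x,u)$ that can occur lie in a fixed rectangle of area $O(N)$, and likewise for $\Lambda_2$. So the isometries belong to a set that does not depend on $\pi$ and whose size is bounded in terms of $N$.

\emph{Step 3: changing the tiling.} The folded path splits into at most $3N$ pieces. Each is a path in some $T_{w(g)}$ with $g$ admissible, and lies in a disc $B_{5r}(z)$ with $z\in r\ZZ^2$. Since $|w(g)-w'|\le3\cdot10^4\kappa/r$, Lemma~\ref{transport} applies to each piece with an absolute constant $K$. We obtain an $m$-rearrangement of $\pi$ in $T_{w'}$ with isometries from a set of size at most $m$. This set does not depend on $\pi$, and $m$ depends only on $N$.

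There is a constant $C_1$, \emph{independent of $N$}, such that the trace starts within distance $C_1r$ of $z_1$, ends at least $0.49Nr-C_1r$ to the right of $z_1$, and stays within distance $C_1r+2\rho N$ of the horizontal line through $z_1$. Fix $N\ge2000C_1$. Then the trace starts at least $Nr/30$ to the left of $R$, ends at least $Nr/30$ to the right of $R$, and stays within distance $Nr/1000$ of the axis. For large $n$, Lemma~\ref{transfer} gives the asserted crossing of $R$.

\emph{Step 4: a circuit.} Since $\zeta\XX=\XX$, the same bound holds for the rotations of $R$ by multiples of $72^\circ$. Centre five such rectangles on the sides of a regular pentagon of inradius $6n/5$ about the origin. They lie in $A_n$, and lengthwise crossings of all five contain a circuit. The Harris inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
For fixed $n$, the left-hand side of \eqref{sub} is non-increasing in $p$ and equals $1$ at $p=0$. It is continuous, because the event depends on boundedly many sites. So white is subcritical on an interval $[0,p_-[$ with $p_->0$. Likewise black is subcritical on an interval $]p_+,1]$ with $p_+<1$.

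Let $p>p_+$. By Lemma~\ref{finite}, the probability of a black circuit around $B_n(z)$ decays exponentially in $n$, uniformly in $T$ and $z$. So does the probability that $A_n$ contains no white circuit. A disc that is not surrounded by a black circuit meets an infinite white cluster. Together with the Borel--Cantelli lemma, (C) and the Harris inequality, this gives the assertions of (ii) for $p>p_+$. In particular $p_-\le p_+$.

For the converse, let $p<p'<p_+$. Black is not subcritical at $p_+$, so Theorem~\ref{defects} applies. We pass from $p_+$ to $p'$ by recolouring each white random site black, independently with probability $1-p'/p_+\ge p_+-p'$. Hence the event $E_n$ that $A_n$ contains a black circuit satisfies
\begin{equation}\label{sprinkle}
\PP_{T,q}(E_n)\ge c_0(p_+-p')^{m_0}\qquad\text{for all }T\in\XX,\ n\ge n_0,\ q\le p'.
\end{equation}
If a site $x$ is pivotal for $E_n$, then a white curve joins $\partial B_2(x)$ to $\partial B_{n/3}(x)$. Apply \eqref{sprinkle} to well separated annuli about $x$. We see that the probability of being pivotal is at most some $\iota_n\to0$, uniformly in $T$, $x$ and $q\le p'$. Talagrand's inequality \cite[Cor.~1.2]{Tal94} states that a monotone event $E$ whose pivotal probabilities are at most $\iota$ obeys
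\[
\Big|\frac{\mathrm d}{\mathrm dq}\PP_q(E)\Big|\ge c\,\PP_q(E)\big(1-\PP_q(E)\big)\log(1/\iota)
\]
with a universal $c>0$. Integrating over $[p,p']$ and using \eqref{sprinkle}, we get $\inf_T\PP_{T,p}(E_n)\to1$. Thus $p<p_-$. We conclude that $p_-=p_+=:p_c$, and (i) follows from Lemma~\ref{finite}.
\end{proof}

\section{Proofs of results in Section~\ref{sec:crit}}

Until the proof of Corollary~\ref{cont} we take $p=p_c$. Neither colour is subcritical, so Theorem~\ref{defects} applies to both.

\subsection{Gluing mirror images}

Two curves of the same colour are \emph{separate} if no cell of that colour meets both.

\begin{lemma}\label{tight}
Let $\eta>0$. The maximal number of pairwise separate curves of a given colour in $B_R$ with diameter at least $\eta R$ has expectation at most $C(\eta)$, for all $T\in\XX$ and all sufficiently large $R$.
\end{lemma}

\begin{proof}
Each such curve crosses one of $O(\eta^{-2})$ annuli $z+A_n$ with $n=\eta R/5$. Let $Z$ be the maximal number of separate crossings of one annulus. A circuit of the other colour with at most $m_0$ defects forces $Z\le m_0$. Hence the BK inequality gives $\PP\big(Z\ge k(m_0+1)\big)\le(1-c_0)^k$ for all $k$.
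\end{proof}

\begin{lemma}\label{glue}
For $\eta,c\in\,]0,1[$ there is $c'>0$ such that the following holds for all sufficiently large $R$. Let $X\in\XX$ be invariant under the reflections $\sigma_0,\sigma_1$ in two lines $M_0,M_1$ through the origin, which may coincide. Let $G$ be the group they generate, and put
\[
S_i:=\{z\in B_{2R}:\dist(z,M_i)\le\eta R\}.
\]
Let $\Gamma$ be a family of curves in $B_R$, each with two marked subarcs, the $i$-th of which lies in $S_i$ and joins its two straight sides. Suppose that some curve of $\Gamma$ is white with probability at least $c$.

Then, with probability at least $c'$, there are white curves $\gamma_g\in g\Gamma$, $g\in G$, such that the $i$-th marked arcs of $\gamma_g$ and $\gamma_{g\sigma_i}$ are joined by a white curve in $gS_i$, for all $g$ and $i$. The same holds for black.
\end{lemma}

\begin{proof}
Write $E(\Gamma)$ for the event that some curve of $\Gamma$ is white. We first consider one line, with reflection $\sigma$ and strip $S$, and prove the following.

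\emph{Claim. There are a subfamily $\Gamma'\subseteq\Gamma$ and an increasing event $H$, with $\PP(E(\Gamma'))$ and $\PP(H)$ bounded below in terms of $\eta$ and $c$, such that on $H$ the marked arcs of any two white curves $\gamma\in\Gamma'$ and $\gamma'\in\sigma\Gamma'$ are joined by a white curve in $S$.}

Choose coordinates in which the line is $\{x=0\}$, and put $h:=\eta R$. The marked arc of $\gamma$ joins $(-h,a(\gamma))$ to $(h,b(\gamma))$. For its mirror image the two heights are exchanged. Fix an even $k$ with $\sqrt{ck/8}\ge C(\eta/4)+1$, where $C(\cdot)$ is the constant of Lemma~\ref{tight}, and put $\delta:=c/(12k)$.

Suppose that, for some $t$, one of the subfamilies $\{a\le t\le b\}$ and $\{b\le t\le a\}$ contains a white curve with probability at least $\delta$. Take it as $\Gamma'$. The marked arcs of $\gamma\in\Gamma'$ and $\gamma'\in\sigma\Gamma'$ always intersect, so the claim holds with the sure event $H$.

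Suppose now that there is no such $t$. In each configuration of $E(\Gamma)$ select a white curve of $\Gamma$. The distribution of its height $a$ has total mass at least $c$, and its atoms have mass at most $2\delta$. So there are $t_0<\dots<t_k$ such that each interval $I_i:=\,]t_{i-1},t_i[$ has mass at least $c/k-4\delta$. If $a\in I_i$ and $b\notin I_i$, then $a\le t_i\le b$ or $b\le t_{i-1}\le a$. Hence the subfamily $\Gamma_i:=\{a,b\in I_i\}$ obeys
\[
\PP(E(\Gamma_i))\ge c/k-6\delta=c/(2k).
\]
Let $F_i$ be the event that a white curve in $B_R\cap\{-h\le x\le-h/2\}$ joins $\{-h\}\times I_i$ to $\{x=-h/2\}$. The event $E(\Gamma_i)$ implies $F_i$ and its mirror image, which are independent and equally likely. Thus $\PP(F_i)\ge\sqrt{c/(2k)}$.

Let $H_i$ be the event that a white curve in $S\cap\{x\le0\}$ joins two points of $\{x=-h\}$, one below and one above $I_i$. For each even $i$ for which $F_i$ occurs, take a curve realising it, and keep only the part after its last visit to $\{x=-3h/4\}$. If the parts belonging to $i<j$ are not separate, then $H_{i+1}$ occurs. Lemma~\ref{tight} therefore yields
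\[
\sqrt{ck/8}\le\sum_{i\text{ even}}\PP(F_i)\le C(\eta/4)+k\sum_i\PP(H_i).
\]
So $\PP(H_i)\ge k^{-2}$ for some $i$. A curve realising $H_i$ meets every curve in $S$ from $\{-h\}\times I_i$ to $\{x=h\}$. The claim follows with $\Gamma':=\Gamma_i$ and $H:=H_i$.

Apply the claim to $M_0$, and then to $M_1$ and the resulting subfamily. We obtain a family $\Gamma''$ and two events $H^0,H^1$. The group $G$ has order at most $20$, as it preserves the set of edge directions. By the Harris inequality, all $G$-images of $E(\Gamma'')$, $H^0$ and $H^1$ occur together with probability bounded below.
\end{proof}

\subsection{Robinson triangles}

We recall the hierarchical structure of Penrose tilings \cite[Sect.~10.3]{GS87}. A \emph{half-kite} $(\pt a,\pt b,\pt c)$ has angles $36^\circ,72^\circ,72^\circ$, and $\pt{ab}$ is the axis of the kite. We call $\pt a$ its \emph{apex}, $\pt{ab}$ and $\pt{ac}$ its \emph{legs}, and $\pt{bc}$ its \emph{base}. A \emph{half-dart} $(\pt d,\pt e,\pt f)$ has angles $36^\circ,108^\circ,36^\circ$, and $\pt{de}$ is the axis of the dart.

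Every $T\in\XX$ determines tilings by such triangles of \emph{levels} $k=0,1,\dots$, with longest edges $\ell_k=\varphi^k\ell_0$. Level $0$ and $T$ determine each other by local rules that commute with isometries. Level $k-1$ arises from level $k$ by the subdivision
\begin{equation}\label{subst}
\begin{aligned}
(\pt a,\pt b,\pt c)&\ \to\ \text{half-kites }(\pt c,\pt u,\pt b),\ (\pt c,\pt u,\pt v)\text{ and half-dart }(\pt a,\pt v,\pt u),\\
(\pt d,\pt e,\pt f)&\ \to\ \text{half-kite }(\pt d,\pt e,\pt s)\text{ and half-dart }(\pt f,\pt s,\pt e).
\end{aligned}
\end{equation}
Here $\pt u\in\pt{ab}$, $\pt v\in\pt{ac}$, $\pt s\in\pt{df}$ and $|\pt{au}|=|\pt{cv}|=|\pt{ds}|=\ell_{k-1}$. Note that $(\pt c,\pt u,\pt a)$ is subdivided exactly like a half-dart. We need two classical facts.
\begin{itemize}
\item[(S)] For each $k$ there is a tiling $X_k=X_{k+2}\in\XX$ in which ten half-kites of level $k$ have their apex at the origin (a \emph{sun}), and ten half-darts of level $k+1$ have their vertex $\pt d$ there (a \emph{star}). It is invariant under the dihedral group $D_5$ of order ten, whose five axes carry the edges at the origin. Its central patch has no other symmetries.
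\item[(F)] The substitution forces the border, compare \cite{AP98}. That is, there is $\beta\in\,]0,1/100[$ such that, for large $k$, a labelled triangle of level $k$ determines the tiling within distance $4\beta\ell_k$ of it.
\end{itemize}
Property (F) can be read off from \eqref{subst}. After two subdivisions, the triangles along the two sides of an edge are mirror images. After three, each of the original vertices is the centre of a sun or a star.

Let $0<\eta\le\beta/10$. For a half-kite $Q$ of level $k$, let $Q^+$ be the triangle obtained by moving the lines of the legs outwards by $\eta\ell_k$ and the line of the base outwards by $\beta\ell_k$. It lies within distance $2\beta\ell_k$ of $Q$. By (F), percolation in $Q^+$ has the same law, up to congruence, for all half-kites of level $k$. An \emph{arm} of $Q$ is a white curve in $Q^+$ that ends on the base of $Q^+$.

We argue by contradiction. The set of tilings that percolate is translation invariant. By ergodicity and the zero-one law, it therefore suffices to refute
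\begin{equation}\label{hyp}
\text{for $\mu$-almost every $T$ there is almost surely an infinite white cluster.}
\end{equation}

\begin{lemma}\label{arms}
Assume \eqref{hyp}. For $\eta\in\,]0,\beta/10]$ and $\delta\in\,]0,1[$ there is $K$ such that the following holds for all large $k$. Let $Q$ be a half-kite of level $k$, and consider the points $z\in Q$ at distance at least $2\eta\ell_k$ from the lines of both legs. For all such $z$ outside a set of area $\delta\ell_k^2$, an arm of $Q$ starts in $B_K(z)$ with probability at least $1-\delta$.
\end{lemma}

\begin{proof}
We take $Q$ in the central sun of $X_k$, with legs on the axes $M_0,M_1$, and write $\ell:=\ell_k$. Fix $K$ and let $k$ be large. Let $\Sigma$ be the cone of those points of the sector spanned by $Q$ that have distance greater than $\eta\ell$ from $M_0$ and $M_1$. It contains $B_K(z)$. Its points have distance greater than $\eta\ell$ from all five axes, and it is disjoint from $gQ^+$ for every $g\in D_5$ other than the identity.

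Suppose that, with probability greater than $\delta$, no arm starts in $B_K(z)$. We claim that a black circuit in $B_{4\ell}$ then surrounds $B_K(z)$ with probability at least some $\delta'=\delta'(\eta,\delta)>0$, which does not depend on $K$.

If there is no arm, then $Q^+\setminus B_K(z)$ contains a black circuit around $B_K(z)$, or a simple black arc that separates this disc from the base and has both ends on the legs of $Q^+$. In the second case there are three possibilities for the pair of legs. One of these four events has probability at least $\delta/4$. We may assume that it concerns arcs with ends on the legs next to $M_i$ and $M_j$, where possibly $i=j$.

Consider the ray from $z$ in the direction of the bisector of the sector. It stays in $\Sigma$ and leaves $Q^+$ through the base. Each of our arcs has odd intersection number with it, and in particular visits $\Sigma$. So an initial and a final subarc cross the strips of half-width $\eta\ell$ about $M_i$ and $M_j$. Mark these subarcs and apply Lemma~\ref{glue} for black, with $R=2\ell$. With probability bounded below, the curves $\gamma_g$ and their connections form a closed black curve in $B_{4\ell}$. Only the part of $\gamma_{\mathrm{id}}$ between its marked arcs meets $\Sigma$. Hence the closed curve avoids $B_K(z)$ and has odd winding number around $z$. This proves the claim.

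Let $f_K(T)$ be the probability of a black circuit around $B_K$. By \eqref{hyp}, $f_K\to0$ almost everywhere, so $\varepsilon_K:=\mu(f_K\ge\delta')\to0$. By the ergodic theorem, the set $\{z:f_K(T-z)\ge\delta'\}$ has density $\varepsilon_K$ for almost every $T$. By linear repetitivity, $T$ contains disjoint copies of the patch of $X_k$ in $B_{5\ell}$ with density at least $1/(C\ell^2)$. So the exceptional points of $Q$ have area at most $C\varepsilon_K\ell^2$. It remains to choose $K$ with $C\varepsilon_K\le\delta$.
\end{proof}

The next lemma is deterministic. Fix a large $k$ and put $h:=\beta\ell_{k-4}$. A \emph{hub} at $x$ is a path-connected white subset of $B_h(x)$ whose convex hull contains $B_{\eta\ell_k}(x)$. For $n\in[100\ell_k,100\ell_{k+1}]$, let $\cQ$ be the set of half-kites of levels $k-4,\dots,k$ that meet $B_{2n}$. Its size is bounded by an absolute constant.

\begin{lemma}\label{net}
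Suppose that a hub has been chosen at each point that is the apex of a member of $\cQ$. Suppose that each $Q\in\cQ$ has an arm that starts within distance $h$ of its apex and meets the hub there. Then $A_n$ contains a white circuit.
\end{lemma}

\begin{proof}
Fix a triangle of level $k$ in $B_{2n}$. For two apexes in it, write $x\sim y$ if their hubs are joined by a white curve within distance $\ell_k$ of the triangle.

Let $Q=(\pt a,\pt b,\pt c)$ be a half-kite of level $i\in\{k-3,\dots,k\}$ in this triangle. We claim that $\pt a\sim\pt c$. Let $Y$ be the union of the hub at $\pt c$ and the arm of $(\pt c,\pt u,\pt b)$. This arm ends at distance $\beta\ell_{i-1}>\eta\ell_i$ beyond the line $\pt{ab}$. The hub has a point at distance at least $\eta\ell_i$ beyond the line $\pt{ac}$. The set $Y$ goes beyond the line $\pt{bc}$ by at most $\max\{h,\eta\ell_{i-1}\}<\beta\ell_i$, and it has distance at least $\ell_i/2$ from $\pt a$. Hence $Y$ contains a curve that joins the two legs of $Q^+$ inside $Q^+$ and separates $B_h(\pt a)\cap Q^+$ from the base. The arm of $Q$ must meet it. This proves the claim.

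The claim for $(\pt c,\pt u,\pt b)$ gives $\pt c\sim\pt b$. So the three vertices of a half-kite of level $k-2$, $k-1$ or $k$ are equivalent. For a half-dart $(\pt d,\pt e,\pt f)$ of level $k$, this gives $\pt d\sim\pt e\sim\pt s$. By \eqref{subst}, $\pt f$ and $\pt s$ are vertices of a half-kite of level $k-2$, so $\pt f\sim\pt s$. Thus the vertices of every triangle of level $k$ in $B_{2n}$ are equivalent. Finally, follow a closed edge path of level $k$ that winds once around the origin within distance $\ell_k$ of the circle $|z|=3n/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
Assume \eqref{hyp}. We apply Lemma~\ref{net} twice, with two different kinds of hub.

\emph{Step 1: there is $c>0$ such that $A_n$ contains a white circuit with probability at least $c$, for all $T$ and all large $n$.}

Fix $J$ with $5\ell_{k-J}\le h$; this condition does not depend on $k$. Put $\eta:=\min\{\beta/10,\varphi^{-J-1}/40\}$. Let $j\in\{k-J-1,k-J\}$, and consider $X:=X_{j-1}$.

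Take a half-dart of the central star of level $j$ in $X$, together with the half-kite of level $j-1$ on the other side of its axis. By \eqref{subst}, their union is subdivided exactly like a half-kite $Q_0=(\pt a,\pt b,\pt c)$ of level $j$ with $\pt c=0$. By (F) at level $j-1$, the tiling in $Q_0^+$ is the same as for a true half-kite of level $j$. So Lemma~\ref{arms} applies to $Q_0$.

The half-kite $(\pt c,\pt u,\pt v)$ has inradius greater than $\ell_j/8$. For each $i\in\{k-4,\dots,k\}$ with $i\equiv j-1\pmod2$, it is contained in a half-kite $Q_i$ of the central sun of level $i$. Apply Lemma~\ref{arms} with $\delta$ sufficiently small in terms of $J$. We find $K$, independent of $k$, and a point $z$ within distance $\ell_j/20$ of the incentre of $(\pt c,\pt u,\pt v)$, such that $Q_0$ and each $Q_i$ have an arm from $B_K(z)$ with probability at least $1/2$ each.

The lines $\pt{cb}$ and $\pt{cu}$ are adjacent axes of $X$, so their reflections generate $D_5$. The disc $B_K(z)$ lies on the same side of both lines as $\pt a$, at distance at least $\ell_j/20$. The base of $Q_0^+$ lies on the other side of both. Its distance from the line $\pt{cb}$ is $\beta\ell_j$, and its distance from the line $\pt{cu}$ is $(\beta-\eta)\ell_j/\varphi\ge\beta\ell_j/2$. Hence every arm of $Q_0$ from $B_K(z)$ crosses the strips of half-width $\beta\ell_j/2$ about both lines. Apply Lemma~\ref{glue} with $R=2\ell_j$. With probability bounded below, a path-connected white set in $B_{4\ell_j}$ meets all ten discs $B_K(gz)$, $g\in D_5$.

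By (C) there is $K'$ such that all white points of $B_K(gz)$ are connected within $B_{K'+1}(gz)$ as soon as the random sites in $B_{K'}(gz)$ are white. Impose this for all $g$, and require arms of all $gQ_i$ from $B_K(gz)$. By the Harris inequality, all of this happens with probability bounded below. On this event there is a hub at the origin that lies in $B_{5\ell_j}\subseteq B_h$ and meets all these arms. Indeed, its convex hull contains $B_{\ell_j/40}\supseteq B_{\eta\ell_k}$.

Now let $T\in\XX$, and let $x$ be the apex of a member of $\cQ$. By (F), the tiling in $B_{4h}(x)$ is congruent to the central patch of $X_{j-1}$ for one of the two values of $j$. By (S) and (F), every half-kite of $\cQ$ with apex $x$ corresponds to some $gQ_i$, together with its enlargement. So the required hub and arms at $x$ exist on an increasing event whose probability is bounded below. The Harris inequality and Lemma~\ref{net} complete Step~1.

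\emph{Step 2: the same probability tends to $1$, uniformly in $T$.}

Let $\delta>0$. Apply Step~1 to sufficiently many well separated concentric annuli. We find $\varepsilon>0$ such that, for large $k$ and for every $x$, a white circuit in $B_h(x)$ surrounds $B_{\varepsilon\ell_k}(x)$ with probability at least $1-\delta$. Now put $\eta:=\min\{\beta/10,\varepsilon/100\}$. Then such a circuit is a hub.

For $Q\in\cQ$, consider the points of $Q$ within distance $\varepsilon\ell_k/2$ of the apex and at distance at least $2\eta\ell_k$ from the lines of the legs. They form a set of area at least $c\varepsilon^2\ell_k^2$. By Lemma~\ref{arms}, for large $k$, an arm of $Q$ starts within distance $\varepsilon\ell_k$ of the apex with probability at least $1-\delta$. Such an arm meets the hub. By Lemma~\ref{net}, $A_n$ contains a white circuit with probability at least $1-2|\cQ|\delta$.

Step~2 shows that black is subcritical at $p_c$, which contradicts Theorem~\ref{sharp}. So \eqref{hyp} is false. The same argument applies with the colours exchanged.
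\end{proof}

\begin{proof}[Proof of Corollary~\ref{cont}]
Define $\theta_n$ like $\theta$, using the event that the white cluster of $x$ leaves $B_n(x)$. The functions $\theta_n$ are continuous and decrease to $\theta$. So $\theta$ is upper semicontinuous. By Theorems~\ref{sharp} and~\ref{crit} it vanishes precisely on $[0,p_c]$, and hence it is continuous at every point of this interval. A finite white cluster that leaves $B_n(x)$ is surrounded by a black circuit of diameter at least $n$. By Theorem~\ref{sharp}(ii) and monotonicity, $\theta_n\to\theta$ uniformly on $[p,1]$ for each $p>p_c$. This proves continuity.

The event defining $\theta_n$ is local, and $\XX$ is uniquely ergodic. By the ergodic theorem for random colourings \cite[Thm.~3.11]{MR13}, the vertices at which it occurs almost surely have density $\theta_n(p_c)$, for every $T\in\XX$. Let $n\to\infty$.
\end{proof}

\section{Proofs of results in Section~\ref{sec:lif}}

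\begin{proof}[Proof of Corollary~\ref{lif}]
We follow \cite{KM06,MR07}. All clusters are finite. The smallest non-zero eigenvalue of the Laplacian of a connected graph with $s$ vertices is at least $s^{-2}$. So only clusters with at least $E^{-1/2}$ vertices contribute to $N(E)-N(0)$, and the upper bound follows from Theorem~\ref{sharp}(i).

For the lower bound put $s:=\lceil\pi E^{-1/2}\rceil$. Vertex degrees are at most $7$. So the cluster of a vertex $x$ is a prescribed path with $s$ vertices starting at $x$ with probability at least $\big(p(1-p)^7\big)^s$. Such a path has the eigenvalue $2-2\cos(\pi/s)\in\,]0,E]$. The square of the normalised eigenfunction at $x$ is $\frac2s\cos^2\frac{\pi}{2s}\ge\frac1s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB87} M. Aizenman and D. J. Barsky, \emph{Sharpness of the phase transition in percolation models}, Commun. Math. Phys. \textbf{108}, 489--526 (1987).

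\bibitem{ACCFR83} M. Aizenman, J. T. Chayes, L. Chayes, J. Fr\"ohlich and L. Russo, \emph{On a sharp transition from area law to perimeter law in a system of random surfaces}, Commun. Math. Phys. \textbf{92}, 19--69 (1983).

\bibitem{AP98} J. E. Anderson and I. F. Putnam, \emph{Topological invariants for substitution tilings and their associated $C^*$-algebras}, Ergodic Theory Dynam. Systems \textbf{18}, 509--537 (1998).

\bibitem{AH17} O. Angel and T. Hutchcroft, \emph{Counterexamples for percolation on unimodular random graphs}, arXiv:1710.03003.

\bibitem{AV08} T. Antunovi\'c and I. Veseli\'c, \emph{Sharpness of the phase transition and exponential decay of the subcritical cluster size for percolation on quasi-transitive graphs}, J. Stat. Phys. \textbf{130}, 983--1009 (2008).

\bibitem{BG13} M. Baake and U. Grimm, \emph{Aperiodic order, Vol.~1}, Cambridge University Press, Cambridge, 2013.

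\bibitem{BK85} J. van den Berg and H. Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. \textbf{22}, 556--569 (1985).

\bibitem{BPT17} D. Beringer, G. Pete and \'A. Tim\'ar, \emph{On percolation critical probabilities and unimodular random graphs}, arXiv:1609.07043.

\bibitem{BR06} B. Bollob\'as and O. Riordan, \emph{Sharp thresholds and percolation in the plane}, Random Structures Algorithms \textbf{29}, 524--548 (2006).

\bibitem{dB81} N. G. de Bruijn, \emph{Algebraic theory of Penrose's non-periodic tilings of the plane I, II}, Indag. Math. \textbf{43}, 39--66 (1981).

\bibitem{CCD88} J. T. Chayes, L. Chayes and R. Durrett, \emph{Connectivity properties of Mandelbrot's percolation process}, Probab. Theory Related Fields \textbf{77}, 307--324 (1988).

\bibitem{Gou26} J.-B. Gou\'er\'e, \emph{On the proof of the Kozma--Nitzan conjecture}, arXiv:2610.30063.

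\bibitem{Gri99} G. Grimmett, \emph{Percolation}, 2nd ed., Springer, Berlin, 1999.

\bibitem{GM14} G. R. Grimmett and I. Manolescu, \emph{Bond percolation on isoradial graphs: criticality and universality}, Probab. Theory Related Fields \textbf{159}, 273--327 (2014).

\bibitem{GM90} G. R. Grimmett and J. M. Marstrand, \emph{The supercritical phase of percolation is well behaved}, Proc. Roy. Soc. London Ser. A \textbf{430}, 439--457 (1990).

\bibitem{GS87} B. Gr\"unbaum and G. C. Shephard, \emph{Tilings and patterns}, Freeman, New York, 1987.

\bibitem{HW62} J. M. Hammersley and D. J. A. Welsh, \emph{Further results on the rate of convergence to the connective constant of the hypercubical lattice}, Quart. J. Math. \textbf{13}, 108--110 (1962).

\bibitem{Har60} T. E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. \textbf{56}, 13--20 (1960).

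\bibitem{Hof98} A. Hof, \emph{Percolation on Penrose tilings}, Canad. Math. Bull. \textbf{41}, 166--177 (1998).

\bibitem{Kes80} H. Kesten, \emph{The critical probability of bond percolation on the square lattice equals $1/2$}, Commun. Math. Phys. \textbf{74}, 41--59 (1980).

\bibitem{KM06} W. Kirsch and P. M\"uller, \emph{Spectral properties of the Laplacian on bond-percolation graphs}, Math. Z. \textbf{252}, 899--916 (2006).

\bibitem{KST23} L. K\"ohler-Schindler and V. Tassion, \emph{Crossing probabilities for planar percolation}, Duke Math. J. \textbf{172}, 809--838 (2023).

\bibitem{KN24} G. Kozma and S. Nitzan, \emph{A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality}, arXiv:2401.12397.

\bibitem{Men86} M. V. Menshikov, \emph{Coincidence of critical points in percolation problems}, Soviet Math. Dokl. \textbf{33}, 856--859 (1986).

\bibitem{MR07} P. M\"uller and C. Richard, \emph{Random colourings of aperiodic graphs: Ergodic and spectral properties}, arXiv:0709.0821.

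\bibitem{MR13} P. M\"uller and C. Richard, \emph{Ergodic properties of randomly coloured point sets}, Canad. J. Math. \textbf{65}, 349--402 (2013).

\bibitem{OAI26} OpenAI, \emph{No percolation at criticality on quasi-transitive graphs}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Rob96} E. A. Robinson, Jr., \emph{The dynamical properties of Penrose tilings}, Trans. Amer. Math. Soc. \textbf{348}, 4447--4464 (1996).

\bibitem{Rus78} L. Russo, \emph{A note on percolation}, Z. Wahrsch. Verw. Gebiete \textbf{43}, 39--48 (1978).

\bibitem{SW78} P. D. Seymour and D. J. A. Welsh, \emph{Percolation probabilities on the square lattice}, Ann. Discrete Math. \textbf{3}, 227--245 (1978).

\bibitem{Tal94} M. Talagrand, \emph{On Russo's approximate zero-one law}, Ann. Probab. \textbf{22}, 1576--1587 (1994).

\bibitem{Tas16} V. Tassion, \emph{Crossing probabilities for Voronoi percolation}, Ann. Probab. \textbf{44}, 3385--3398 (2016).

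\end{thebibliography}

\end{document}
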